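\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\ii}{\mathrm i}
\newcommand{\D}{\mathsf D}
\newcommand{\K}{\mathsf K}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\title{Universality of the KPZ equation without weak asymmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider one-dimensional conservative lattice gases of finite range which preserve the Bernoulli measures. We prove that their stationary density and height fluctuations converge to the KPZ equation whenever the curvature of the flux tends to zero. We assume no weak asymmetry, no gradient condition and no closeness to a reversible dynamics. The rates may even be kept fixed while only the density moves. The effective diffusivity carries an explicit logarithmic correction. As consequences, we obtain the exact $\sqrt{\log t}$ law at an inflection point of the flux, and Gaussian limits at every density where the curvature vanishes.
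\end{abstract}

\maketitle

\section{Introduction}

The equation of Kardar, Parisi and Zhang \cite{KPZ},
\begin{equation}\label{kpz}
\partial_t h=\Delta h-b(\partial_x h)^2+\sqrt2\,\xi ,
\end{equation}
where $\xi$ is a space-time white noise, models a growing interface. Its slope $Y=\partial_xh$ is expected to describe the density fluctuations of one-dimensional driven systems with one conservation law. The heuristic derivation uses very little. One expands the macroscopic flux $j$ around the mean density $\rho$ and removes the linear term by a change of frame. The coefficient $b$ is then proportional to $j''(\rho)$, and the equation should appear whenever this curvature is small.

Rigorous derivations assume more. Bertini and Giacomin \cite{BG} treated the weakly asymmetric simple exclusion process. Gon\c{c}alves and Jara \cite{GJ,GJ2} introduced energy solutions and the second-order Boltzmann--Gibbs principle, and treated weakly asymmetric gradient systems. Gubinelli and Perkowski \cite{GP1} proved uniqueness for the refined notion of solution of \cite{GuJ}. Further classes of models are covered in \cite{GJS,DT,HQ,Yang}. In these works the whole irreversible part of the dynamics is small, so that every nonlinear term beyond the quadratic one disappears by power counting.

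The curvature can be small for other reasons. A strongly driven gas may have a flux with an inflection point, and the density may be close to it. The cubic term of the flux is then marginal and has a coefficient of order one. At the inflection point itself the diffusivity is predicted to grow like $\sqrt{\log t}$, and the height to fluctuate like $t^{1/4}(\log t)^{1/8}$; see \cite{DS,PBMH} and the discussion in \cite{QV}. A Gaussian behavior in the absence of the quadratic term is also conjectured in the introduction of \cite{GJ}. To our knowledge, the best results for such lattice gases are those of Quastel and Valk\'o \cite{QV}. They bound the diffusivity between $\log\log t$ and $\log t$ in a Tauberian sense, and they show that it is bounded if $j'''(\rho)$ vanishes too. Gaussian limits with a vanishing asymmetry are proved in \cite{GJSi}. For the marginal problem in dimension two, Yau's estimates \cite{Yau} have recently been upgraded to sharp asymptotics and scaling limits \cite{CMT,CKM,Mou}.

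In this article we show that, among elliptic lattice gases with Bernoulli invariant measures, small curvature is the only hypothesis needed. We take an arbitrary convergent sequence of gases and densities along which $j''\to0$. We observe it on the length scale $n$ and the time scale $n^2/D_n$, where
\[
D_n^2=D_*^2+\frac{\chi^2\,(j''')^2}{6\sqrt3\,\pi}\,\log n,\qquad \chi=\rho(1-\rho),
\]
and $D_*$ is a finite Green--Kubo constant. We prove that the fluctuations converge to \eqref{kpz} with $b=\lim \sqrt{\chi n}\,j''/(2D_n)$. This one statement covers weak asymmetry, perturbations of irreversible gases with no flux, fixed gases near an inflection point, and all intermediate regimes. The case $b=0$ gives the predictions recalled above, with exact constants.

The main tool is an approximate fluctuation-dissipation equation. Such equations go back to Landim and Yau \cite{LY}, who control the corrector by truncating the degree of its expansion in orthogonal polynomials; see also \cite{CLO}. We truncate the \emph{diameter} of the monomials instead. The commutator of this truncation with the generator involves only the leftmost and rightmost points of a monomial. Beyond those points there is free space, and this yields estimates which are uniform in the degree. They allow us to localize an exact solution of a finite-dimensional problem at every dyadic scale. We then show that the \emph{product} of the forward and backward diffusivities increases by the same explicit amount from each scale to the next.

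Several ingredients are borrowed. The description of monomials by their gaps is used in \cite{QV}. Renormalizing a diffusivity scale by scale through homogenization is the approach of \cite{CMOW,ABK} to diffusions in a critical random drift. Passing to the limit through resolvents follows \cite{CMT}, and the analysis of the limiting generator follows \cite{GP2}.

Our results have three limitations. Convergence is in the sense of finite-dimensional distributions, from the stationary state. The Bernoulli measures must be invariant, so we do not cover perturbations such as those of \cite{Yang}. Finally, we say nothing about a fixed nonzero curvature, where the KPZ fixed point is expected.

The article is organized as follows. Section \ref{s2} contains the model and the results. In Section \ref{s3} we prove the fluctuation-dissipation equation: the basic inequalities are in Section \ref{s3.1}, a two-scale expansion in Section \ref{s3.2}, and the multiscale analysis in Section \ref{s3.3}. In Section \ref{s4} we prove convergence of the density field. Section \ref{s5} treats the diffusivity and the height. Appendix \ref{A} characterizes the resolvent of the limit.

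\section{Notation and results}\label{s2}

\subsection{The model}
Let $\Omega=\{0,1\}^{\bb Z}$, let $\tau_x$ be the translations, and let $\nu_\rho$ be the Bernoulli product measure of density $\rho$. Fix $R\in\bb N$ and $\epsilon_0>0$, and put $\Lambda=\{0,\dots,R\}$. Given rates $c(\omega,\omega')\ge0$ for $\omega,\omega'\in\{0,1\}^\Lambda$, consider the Markov process $\eta_t$ with generator
\[
L=\sum_{x\in\bb Z}L_x,\qquad L_xf(\eta)=\sum_{\omega'}c(\tau_x\eta|_\Lambda,\omega')\{f(\eta^{x,\omega'})-f(\eta)\}.
\]
Here $\eta^{x,\omega'}$ is obtained by writing $\omega'$ in the window $x+\Lambda$. We call it a \emph{lattice gas} if the following conditions hold.
\begin{itemize}
\item[i)] \emph{Conservation}: $c(\omega,\omega')=0$ unless $\omega$ and $\omega'$ have the same number of particles.
\item[ii)] \emph{Invariance}: every $\nu_\rho$ is invariant.
\item[iii)] \emph{Ellipticity}: $c\le\epsilon_0^{-1}$, and for every $\rho$ and every local $f$,
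\[
-\int fLf\,d\nu_\rho\ge\epsilon_0\sum_x\int\{f(\eta^{x,x+1})-f(\eta)\}^2d\nu_\rho ,
\]
where $\eta^{x,x+1}$ is obtained by exchanging $\eta(x)$ and $\eta(x+1)$.
\end{itemize}
Condition iii) holds for some $\epsilon_0$ if every nearest-neighbor exchange has positive rate in at least one direction. The class contains the gradient speed-change processes of \cite{GJ} with any asymmetry, and the one-dimensional gases of \cite{QV}. The \emph{flux} is the polynomial
\[
j(\rho)=\int W\,d\nu_\rho,\qquad W(\eta)=\sum_{\omega'}c(\eta|_\Lambda,\omega')\sum_{y\in\Lambda}y\{\omega'(y)-\eta(y)\}.
\]
For example, let a particle jump from $x$ to an empty site $x+1$ at rate $1+2\eta(x-1)+2\eta(x+2)$. Then $j(\rho)=\rho(1-\rho)(1+4\rho)$, which has an inflection point at $\rho=1/4$.

The process always starts from $\nu_\rho$ with $0<\rho<1$, and we write
\[
\chi=\rho(1-\rho),\qquad v=j'(\rho),\qquad \beta=\tfrac12\sqrt\chi\,j''(\rho),\qquad \gamma=\tfrac16\chi\,j'''(\rho).
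\]

\subsection{Scaling limits}
The spreading of density fluctuations is measured by the diffusivity
\[
D(t)=\frac1{2t\chi}\sum_{x\in\bb Z}(x-vt)^2\,\mathrm{Cov}\big(\eta_t(x),\eta_0(0)\big).
\]

\begin{theorem}\label{t1}
Consider a lattice gas and a density with $j''(\rho)=0$. If $j'''(\rho)=0$, then $D(t)$ converges to a limit $D_*\in(0,\infty)$. If $j'''(\rho)\ne0$, then
\[
D(t)=\frac{\chi\,|j'''(\rho)|}{\sqrt{12\sqrt3\,\pi}}\,\sqrt{\log t}\,\Big(1+O\big((\log t)^{-1/48}\big)\Big).
\]
\end{theorem}

In the second case we set $D_*=0$.

Now let $n\to\infty$ along any sequence of positive numbers. For each $n$ take a lattice gas, with the same $R$ and $\epsilon_0$, and a density $\rho_n$. Assume that the rates converge, that $\rho_n\to\rho\in(0,1)$, and that the limiting gas has $j''(\rho)=0$. Let $D_*$ be the constant of the limiting gas, and let $\chi_n,v_n,\beta_n,\gamma_n$ refer to the $n$-th gas. Define
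\begin{equation}\label{Dn}
D_n=\Big(D_*^2+\frac{2\sqrt3}{\pi}\,\gamma_n^2\log n\Big)^{1/2},\qquad t_n=\frac{n^2}{D_n}.
\end{equation}
For a Schwartz function $\varphi$, the density fluctuation field is
\[
Y^n_t(\varphi)=\frac1{\sqrt{\chi_nn}}\sum_{x\in\bb Z}\big(\eta_{tt_n}(x)-\rho_n\big)\,\varphi\Big(\frac{x-v_ntt_n}{n}\Big).
\]

\subsection{KPZ equation}
Let $h$ be the solution of \eqref{kpz} started from a standard two-sided Brownian motion. For $b\neq0$ this means the Cole--Hopf solution $h=-b^{-1}\log Z$, where $\partial_tZ=\Delta Z-\sqrt2\,bZ\xi$. The process $Y=\partial_xh$ is the stationary solution of
\begin{equation}\label{sbe}
\partial_tY=\Delta Y-b\,\partial_x(Y^2)+\sqrt2\,\partial_x\xi ,
\end{equation}
and each $Y_t$ is a standard white noise. Our main result is the following.

\begin{theorem}[Equilibrium fluctuations]\label{t2}
Assume that $\beta_n\sqrt n/D_n\to b\in\bb R$. Then the finite-dimensional distributions of $Y^n$ converge to those of the stationary solution of \eqref{sbe}.
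\end{theorem}

The hypothesis only selects the scale of observation. Indeed, take any convergent sequence of gases and densities whose curvatures are nonzero and tend to zero. To each of them one can attach a scale $n$ such that $|\beta_n|\sqrt n/D_n\to1$. For an asymmetry of order $n^{-1/2}$ we have $D_n\to D_*$, and we recover the limit of \cite{GJ,GJ2}. At the other extreme, the dynamics need not depend on $n$ at all.

\begin{corollary}
Fix a lattice gas with $j''(\rho)=0$ and $j'''(\rho)\neq0$, and let $\rho_n=\rho+a\sqrt{\chi\log n/n}$ with $a\in\bb R$. Then $Y^n$ converges to the solution of \eqref{sbe} with
\[
b=\operatorname{sgn}\big(j'''(\rho)\big)\,a\,\sqrt{3\sqrt3\,\pi/2}.
\]
\end{corollary}

\subsection{Current fluctuations and growing interfaces}
Let $\mathsf J_t(x)$ be the net number of particles that cross from $(-\infty,x]$ to $(x,\infty)$ up to time $t$. Define the height by
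\[
\mathsf h_0(0)=0,\qquad \mathsf h_0(x)-\mathsf h_0(x-1)=\eta_0(x),\qquad \mathsf h_t(x)=\mathsf h_0(x)-\mathsf J_t(x).
\]
Let $h^n_t(x)$ be the variable $(\chi_nn)^{-1/2}\,\mathsf h_{tt_n}(\lfloor nx+v_ntt_n\rfloor)$ minus its mean.

\begin{theorem}\label{t3}
Under the hypotheses of Theorem \ref{t2}, the finite-dimensional distributions of $h^n_t(x)$ converge to those of $h_t(x)-E[h_t(x)]$.
\end{theorem}

For $b=0$ the process $t\mapsto h_t(0)$ is Gaussian, with stationary increments and variance $2\sqrt{t/\pi}$. This gives the $t^{1/4}(\log t)^{1/8}$ law.

\begin{corollary}
Fix a lattice gas with $j''(\rho)=0$. Center the process $t\mapsto\mathsf h_{Tt}(\lfloor vTt\rfloor)$ and divide it by $(4\chi^2TD(T)/\pi)^{1/4}$. As $T\to\infty$, its finite-dimensional distributions converge to those of a standard fractional Brownian motion of Hurst index $1/4$.
\end{corollary}

\section{The fluctuation-dissipation equation}\label{s3}

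In this section we fix one gas and one density. Constants depend only on $R$, $\epsilon_0$, a lower bound for $\chi$, and the parameters $M$ and $p$ when these occur.

Put $\Psi_x=(\eta(x)-\rho)/\sqrt\chi$ and $\Psi_A=\prod_{x\in A}\Psi_x$ for finite $A\subset\bb Z$. We identify $f\in L^2(\nu_\rho)$ with its coefficients $f(A)$ in this orthonormal basis, and we call $|A|$ the degree. The generator has the kernel $L(A,A')=\int\Psi_AL\Psi_{A'}\,d\nu_\rho$. By condition ii), its adjoint $L^*$ is the lattice gas with rates $c(\omega',\omega)$, whose flux is $-j$. We use three properties.
\begin{itemize}
\item[(K1)] If $L(A,A')\neq0$, then $A\triangle A'$ lies in a translate of $\Lambda$, and every point of either set is within distance $R$ of the other set.
\item[(K2)] If $A$ is a union of sets at mutual distances larger than $R$, then $L$ and $L^*$ act on $\Psi_A$ by the Leibniz rule.
\item[(K3)] If $\one_m$ is the indicator of the sets with $m$ points, then $L\one_m=L^*\one_m=0$.
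\end{itemize}
The first two follow from the finite range of $L$ and $L^*$. For the third, $(L\one_m)(A)$ is the coefficient of $z^m$ in $\int L^*\Psi_A\,d\nu_{\rho+\sqrt\chi z}=0$.

For $k\in(-\pi,\pi]$, let $\mc H_k$ be the space of functions on nonempty finite sets with $f(A+1)=e^{\ii k}f(A)$ and $\|f\|<\infty$, where
\[
\|f\|^2=\sum_{\min A=0}|f(A)|^2,\qquad \|f\|_1^2=\sum_{\min A=0}\sum_x|f(A^{x,x+1})-f(A)|^2 .
\]
Here $A^{x,x+1}$ is the image of $A$ under the exchange of $x$ and $x+1$. We put $\|f\|_{1,n}^2=\|f\|_1^2+n^{-2}\|f\|^2$, and we write $\|\cdot\|_{-1,n}$ for the dual norm. The same notation is used in $L^2(\nu_\rho)$, with sums over all $A$.

The mean-zero part of $L^2(\nu_\rho)$ is the direct integral of the spaces $\mc H_k$, and $L$ acts on each of them by the same kernel. Condition iii) gives
\begin{equation}\label{ell}
C^{-1}\|f\|_1^2\le-\re\<f,Lf\>\le C\|f\|_1^2
\end{equation}
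for finitely supported $f$. By (K1), the kernel restricted to transitions that change $\min A$ or $\max A$ has bounded row and column sums. Hence the commutator of $L$ with a smooth cutoff of the diameter at scale $r$ has norm $O(1/r)$. It follows that finitely supported functions are a core for $L$ and $L^*$. So \eqref{ell} holds on their domains, and they generate contraction semigroups.

Elements of $\mc H=\mc H_0$ are functions of \emph{shapes}, that is, of sets modulo translation. Let $\delta_1,\delta_2,\delta_3$ be the indicators of the shapes $\{0\}$, $\{0,1\}$, $\{0,1,2\}$. Define bounded operators on $\mc H$ by
\[
J^-(A,A')=L(A,A')(\min A'-\min A),\qquad J^+(A,A')=L(A,A')(\max A'-\max A).
\]
By (K3),
\[
J^\pm\delta_1(A)=\sum_yy\,L(A,\{y\})=\chi^{-1/2}\sum_x\int\Psi_A\,\tau_xW\,d\nu_\rho .
\]
Expanding $j(\rho+\sqrt\chi z)$ in $z$ gives $\<\one_m,J^\pm\delta_1\>=\chi^{(m-1)/2}j^{(m)}(\rho)/m!$. The operators $J^\pm$ of the gas $L^*$ are $-(J^\pm)^*$. We can therefore write
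\begin{equation}\label{w}
J^\pm\delta_1=v\delta_1+\beta\delta_2+w,\qquad (J^\pm)^*\delta_1=v\delta_1+\beta\delta_2+w^\dagger .
\end{equation}
The functions $w$ and $w^\dagger$ live on shapes with at least two points and diameter at most $R$. Both have sum $0$ in degree two and sum $\gamma$ in degree three. Let $d_0=\frac12\sum_yy^2L(\{0\},\{y\})$. Passing from $L$ to $L^*$ preserves $d_0$ and changes $(v,\beta,\gamma,w,w^\dagger)$ into $(-v,-\beta,-\gamma,-w^\dagger,-w)$.

A \emph{corrector of range $\ell$} is a real $G\in\mc H$ which vanishes on $\{0\}$, on $\{0,1\}$, and on all shapes of diameter larger than $\ell$.

\begin{theorem}[Fluctuation-dissipation equation]\label{fd}
Let $n$ be large and assume $\beta^2n\le M\log n$. Put $\varepsilon=(\log n)^{-1/24}$ and $\ell=n\exp\{-(\log n)^{1/3}\}$. There are a number $\D\asymp1+|\gamma|\sqrt{\log n}$ and correctors $G,G^\dagger$ of range $\ell$ such that
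\[
\|G\|_1^2\le C\D,\qquad \|w+LG\|_{-1,n}^2\le C\varepsilon\D,\qquad |d_0+\<w^\dagger,G\>-\D|\le C\varepsilon\D ,
\]
and such that the same holds with $(L,w,w^\dagger,G)$ replaced by $(L^*,w^\dagger,w,G^\dagger)$. If $\gamma=0$, the second bound holds in the norm dual to $\|\cdot\|_1$. Moreover,
\begin{equation}\label{law}
\D^2=UU^\dagger+\frac{2\sqrt3}{\pi}\,\gamma^2\log n+O(\varepsilon\D^2),
\end{equation}
where the numbers $U,U^\dagger=O(\sqrt\D)$ are defined in \eqref{U}.
\end{theorem}

\subsection{Elements of proof}\label{s3.1}
A set with $\min A=0$ is encoded by the word formed by its successive gaps. For $F\in\mc H_k$ and $u\in\mc H$, define $F\otimes_iu\in\mc H_k$ by
\[
(F\otimes_iu)(\mathbf g)=\sum F(\mathbf{ab})\,u(\mathbf d).
\]
The sum runs over the factorizations $\mathbf g=\mathbf{adb}$ in which $\mathbf a$ has length $i-1$. Thus the $i$-th point is blown up into a cluster weighted by $u$, and the points on its right are pushed away. If $F$ has a fixed degree $p\ge i$, the sum has at most one term.

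\begin{lemma}\label{sob}
Let $n\ge2$, $|k|\le M/n$ and $F,H\in\mc H_k$.

\emph{(a)} Let $N_q(H)$ be the norm of $H$ restricted to the sets in which some $q$ consecutive points, among the first $M$ or the last $M$, span at most $M$. Then
\[
N_2(H)^2\le C\|H\|\,\|H\|_{1,n},\qquad N_3(H)^2\le C\log n\,\|H\|_{1,n}^2 .
\]
The restriction of $H$ to the sets with at least two points and diameter at most $\ell$ has squared norm at most $C\ell n\|H\|_{1,n}^2$. If $G\in\mc H$ is supported on such sets, then $\|G\|\le C\ell\|G\|_1$.

\emph{(b)} If $F$ has degree $p$, then $\|F\otimes_iu\|_{-1,n}\le C\|F\|\,\|u\|_{-1,n}$.

\emph{(c)} Let $|u|\le M$ be supported on shapes with at least two points and diameter at most $M$. For $i\le M$, counted from either end,
\[
\|F\otimes_iu\|_{-1,n}\le C\big(\sqrt{\log n}+|\<\one_2,u\>|\sqrt n\big)\|F\|.
\]
\end{lemma}

\begin{proof}
To increase the $i$-th gap from one end by one unit, move the $i$ outer points one step outwards, starting with the outermost. On the left we must then translate the set, which costs a phase $e^{\ii k}$. Hence the discrete derivative of $H$ in any of the first or last $M$ gaps has norm at most $C\|H\|_{1,n}$, whatever the degree. For $k=0$ the bound is $C\|H\|_1$.

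For (a), freeze all the other gaps and apply the standard inequalities
\[
\sup_{\bb N}|f|^2\le2\|f\|\,\|\nabla f\|,\qquad \sup_{\bb N^2}|f|^2\le C\log n\,\big(\|\nabla f\|^2+n^{-2}\|f\|^2\big).
\]
The last two claims of (a) follow from the first inequality and from Poincar\'e's inequality, both applied in the last gap.

For (b), put $H_{\mathbf{a,b}}(\mathbf d)=H(\mathbf{adb})$. A move of the shape $\mathbf d$ is either a move of an interior point of the whole set, or a change in one of its first or last $p$ gaps. Therefore $\sum_{\mathbf{a,b}}\|H_{\mathbf{a,b}}\|_{1,n}^2\le C\|H\|_{1,n}^2$, and we conclude by duality.

For (c), pair with $H$. Clusters with at least three points contribute at most $C\|F\|N_3(H)$. In a cluster with two points we may set the gap equal to $1$ at a cost $C\|F\|\,\|H\|_{1,n}$. What remains is at most $|\<\one_2,u\>|\,\|F\|N_2(H)$.
\end{proof}

The next estimate plays the role of a sector condition. Its constant does not depend on the degree. Put $\Theta_n=\sqrt{\log n}+|\beta|\sqrt n$.

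\begin{lemma}\label{J}
For $G,H\in\mc H$ and $n\ge2$,
\[
|\<H,(J^\pm-v)G\>|\le C\Theta_n\big(\|H\|_{1,n}\|G\|+\|H\|\,\|G\|_{1,n}\big).
\]
If $G$ is a corrector of range $\ell\in[R,n]$, then
\begin{equation}\label{rest}
\|(J^\pm-v)G-\<w^\dagger,G\>\delta_1\|_{-1,n}\le C\Theta_n\sqrt{\ell n}\,\|G\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
By symmetry we treat $J^+$. If $J^+(A,A')\neq0$, translate so that $\max(A\cup A')=0$. Then $0\in A\triangle A'$, and only windows containing $0$ contribute to $L(A,A')$. Therefore
\[
\<H,J^+G\>=\sum_{\Gamma,\Gamma'}J^+(\Gamma,\Gamma')\sum_{A\subset(-\infty,-R)}\overline{H(A\cup\Gamma)}\,G(A\cup\Gamma').
\]
Here $\Gamma,\Gamma'\subset[-R,0]$ satisfy $0\in\Gamma\triangle\Gamma'$, and they are nonempty by (K1). We group the terms according to $(|\Gamma|,|\Gamma'|)$.

If $|\Gamma|\ge3$, they are bounded by $CN_3(H)\|G\|$, and symmetrically if $|\Gamma'|\ge3$. The type $(2,2)$ is bounded by $CN_2(H)N_2(G)$, which is acceptable by Lemma \ref{sob}(a) and Young's inequality.

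In the remaining types, replace $\Gamma$ and $\Gamma'$ by $\{0\}$ or $\{-1,0\}$, keeping their cardinalities. This costs $C(\|H\|_1\|G\|+\|H\|\,\|G\|_1)$. By \eqref{w}, the coefficients of the types $(1,1)$, $(2,1)$, $(1,2)$ add up to $v$, $\beta$, $\beta$. The last two types thus give at most $C|\beta|\{N_2(H)\|G\|+\|H\|N_2(G)\}$. The first gives $v\<H,G\>$, except that the shapes whose last gap is at most $R$ are missing. These contribute at most $CN_2(H)N_2(G)$. This proves the first claim.

By \eqref{w}, the function in \eqref{rest} vanishes on $\{0\}$. It also vanishes on shapes of diameter above $3\ell$. When testing it against $H$, we may thus remove the value $H(\{0\})$ and cut $H$ off smoothly between the diameters $3\ell$ and $6\ell$. By Lemma \ref{sob}(a), the resulting function $H'$ satisfies
\[
\|H'\|\le C\sqrt{\ell n}\,\|H\|_{1,n},\qquad \|H'\|_{1,n}\le C\sqrt{n/\ell}\,\|H\|_{1,n}.
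\]
Now apply the first claim, together with $\|G\|\le C\ell\|G\|_1$.
\end{proof}

We record one more identity. Identify $\mc H_k$ with $\mc H$ by restricting to $\min A=0$. Then $L$ becomes
\begin{equation}\label{Lk}
L(k)=L+\ii kJ^-+k^2Q_k ,
\end{equation}
where $Q_k$ is bounded and analytic in $k$, and $\<\delta_1,Q_0\delta_1\>=-d_0$. Let $G$ be real, finitely supported and zero on $\{0\}$. Apply \eqref{ell} to $\delta_1+\ii kG$, divide by $k^2$ and let $k\to0$. This gives
\begin{equation}\label{pos}
d_0+\<w^\dagger,G\>-\<G,w+LG\>\asymp1+\|G\|_1^2 .
\end{equation}

\subsection{The two-scale expansion}\label{s3.2}
A \emph{kernel at scale $n$} is a function $\psi(y)=n^{-(p-1)/2}\psi_0(y/n)$ on $\bb R^p$ with the following properties. The function $\psi_0$ is smooth and vanishes when $\max y-\min y>M$. Also, for some $|k|\le M/n$,
\[
\psi(y_1+t,\dots,y_p+t)=e^{\ii kt}\psi(y).
\]
Restricted to increasing integer sequences, $\psi$ is an element of $\mc H_k$ of degree $p$ and of bounded norm. Note that $\sum_i\partial_i\psi=\ii k\psi$. Constants may now depend on finitely many derivatives of $\psi_0$.

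For symmetric $\phi$, define $\mc Q\phi=\mc Q_+\phi+\mc Q_-\phi$ by
\[
\mc Q_+\phi=\sum_{i=1}^p\partial_i\phi\otimes_i\delta_2,\qquad \mc Q_-\phi(z)=\sum_{i=1}^{p-1}\partial_{z_i}\big[\phi(z_1,\dots,z_i,z_i,\dots,z_{p-1})\big].
\]
By Lemma \ref{sob}(c) and the bound $\|\cdot\|_{-1,n}\le n\|\cdot\|$, we have $\|\mc Q\phi\|_{-1,n}\le Cn^{-1/2}$.

\begin{lemma}\label{smooth}
If $\phi$ is a symmetric kernel at scale $n$, then
\[
\Big\|(L-\ii kv)\phi-d_0\Delta\phi-\beta\mc Q\phi-\sum_i\partial_i\phi\otimes_iw\Big\|_{-1,n}\le\frac Cn\Big(|\beta|+|\gamma|+\sqrt{\frac{\log n}{n}}\Big).
\]
\end{lemma}

\begin{proof}
Split $A$ into components by cutting at the gaps larger than $R$. By (K2),
\[
L\phi(A)=\sum_\Gamma\sum_{|\Gamma'|=q}L(\Gamma,\Gamma')\,\phi(\Gamma',A\setminus\Gamma),\qquad q=p-|A\setminus\Gamma|,
\]
where $\Gamma$ runs over the components. Only components of bounded size contribute. Expand $\phi$ around the point at which its first $q$ arguments equal $x=\min\Gamma$. The term of order zero vanishes by (K3). If $|A|=p$, we also split $\ii kv\phi(A)=v\sum_i\partial_i\phi(A)$ among the components. By the symmetry of $\phi$, the first-order contribution of $\Gamma$ to $(L-\ii kv)\phi(A)$ is
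\[
u_q(\Gamma)\,\partial_1\phi(x,\dots,x,A\setminus\Gamma),\qquad u_q(\Gamma)=\sum_{|\Gamma'|=q}L(\Gamma,\Gamma')\sum_{y\in\Gamma'}y-qv\one_q(\Gamma).
\]

We need four values of $u_q$. By \eqref{w}, $u_1=\beta\delta_2+w$. By (K3), the sum of $L(\{0\},\Gamma')$ over the translates of any $\Gamma'$ is zero. When $\Gamma=\{0\}$ we may therefore replace $\sum_{y\in\Gamma'}y$ by $q\max\Gamma'$. Then \eqref{w} gives $u_2(\{0\})=2\beta$ and $u_3(\{0\})=3\gamma$.

For the fourth value let $|\Gamma|=2$. Put $X=\sum y\Psi_y$ and $N=\sum\Psi_y$, with sums over a very long interval. We have $\Psi_y^2=1+\vartheta\Psi_y$ with $\vartheta=(1-2\rho)/\sqrt\chi$. Hence $\sum_{y\ne y'}y\Psi_y\Psi_{y'}$ equals $(N-\vartheta)X$ up to a constant. Windows inside the interval conserve $N$, and the other windows do not contribute to the coefficient of $\Psi_\Gamma$. Expanding $(N-\vartheta)\Psi_\Gamma$, we find
\[
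u_2(\Gamma)=\vartheta\,u_1(\Gamma)+\sum_{y\notin\Gamma}u_1(\Gamma\cup\{y\}).
\]
The sum of $u_2$ over the shapes with two points is thus $\vartheta\beta+3\gamma$.

Now group the contributions by the type $(|\Gamma|,q)$. Up to second-order terms, each type is a bounded sum of functions $F\otimes_iu$. Here $u$ is a restriction of $u_q$, the function $F$ has degree $p-q+1$, and $\|F\|\le Cn^{-(q+1)/2}$. The function $F$ includes the indicator that its $i$-th point is isolated. Removing this indicator changes $F$ by $Cn^{-(q+2)/2}$ in norm. We use Lemma \ref{sob}(c) when $|\Gamma|\ge2$, and $\|\cdot\|_{-1,n}\le n\|\cdot\|$ when $|\Gamma|=1$.
\begin{itemize}
\item The types with $q=1$ give $\beta\mc Q_+\phi+\sum_i\partial_i\phi\otimes_iw$, with an error $C\Theta_nn^{-3/2}$.
\item The type $(1,2)$ gives $\beta\mc Q_-\phi$, with an error $C|\beta|/n$.
\item The type $(1,3)$ is bounded by $C|\gamma|/n$.
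\item The type $(2,2)$ is bounded by $C\big(\sqrt{\log n}+|\vartheta\beta+3\gamma|\sqrt n\big)n^{-3/2}$.
\item All the other types are bounded by $Cn^{-3/2}\sqrt{\log n}$.
\end{itemize}
The second-order terms have norm $O(n^{-(q+3)/2})$. Those of type $(1,1)$ add up to $d_0\Delta\phi$, with an error $O(n^{-5/2})$ in norm. The others have dual norm $O(n^{-3/2})$. For $q\ge2$ this is immediate, and for $q=1$ it follows from the bound on $N_2$.
\end{proof}

Let $G$ be a corrector of range $\ell\in[R,n]$, with $n$ large, and put $\sigma=(\ell/n)^{1/3}$. Fix a smooth $\zeta_0:\bb R\to[0,1]$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Define
\[
\zeta(y)=\prod_{i<p}\zeta_0\Big(\frac{y_{i+1}-y_i}{\sigma n}\Big).
\]
For a kernel $\psi$ at scale $n$ we have $\|(1-\zeta)\psi\|\le C\sigma^{1/2}$.

\begin{lemma}\label{cor}
If $\psi$ is a kernel at scale $n$, not necessarily symmetric, then
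\[
\big\|(L-\ii kv)(\zeta\psi\otimes_iG)-\zeta\psi\otimes_iLG-\<w^\dagger,G\>\,\partial_i(\zeta\psi)\big\|_{-1,n}\le C\Theta_n\sigma^{1/2}\|G\|_1 .
\]
\end{lemma}

\begin{proof}
Put $f=\zeta\psi$. Its derivatives of order $a\le2$ have norm $O((\sigma n)^{-a})$. A set in the support of $f\otimes_iG$ consists of one cluster and $p-1$ distant points, so (K2) applies.

Consider first the action of $L$ on the cluster. Moving its endpoints by $\alpha^-$ and $\alpha^+$ changes the argument $y_i$ of $f$ by $\alpha^-$, and the arguments $y_j$, $j>i$, by $\alpha^--\alpha^+$. By Taylor's formula this action gives
\[
f\otimes_iLG+\partial_if\otimes_iJ^-G+\sum_{j>i}\partial_jf\otimes_i(J^--J^+)G ,
\]
with an error of norm $C(\sigma n)^{-2}\|G\|$.

The action on the $j$-th point, $j\neq i$, gives $\partial_jf\otimes_iG$ with the cluster $v\delta_1+\beta\delta_2+w$ inserted at that point, with the same error. By Lemma \ref{sob}(c), the part coming from $\beta\delta_2+w$ has dual norm at most $C\Theta_n(\sigma n)^{-1}\|G\|$.

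Write $J^\pm=v+(J^\pm-v)$. The terms containing $v$ add up to $\ii kv\,f\otimes_iG$. By \eqref{rest} and Lemma \ref{sob}(b), the terms containing $J^\pm-v$ equal $\<w^\dagger,G\>\partial_if$, up to an error of dual norm $C(\sigma n)^{-1}\Theta_n\sqrt{\ell n}\,\|G\|_1$. Since $\|G\|\le C\ell\|G\|_1$ and $\ell=\sigma^3n$, all the errors have the stated size.
\end{proof}

\begin{proposition}\label{two}
Let $\phi$ be a symmetric kernel at scale $n$, and let
\[
\tilde\phi=\phi+\sum_{i=1}^p\zeta\partial_i\phi\otimes_iG .
\]
Then $\|\tilde\phi-\phi\|\le C(\ell/n)\|G\|_1$, and
\begin{multline*}
\big\|(L-\ii kv)\tilde\phi-\big(d_0+\<w^\dagger,G\>\big)\Delta\phi-\beta\mc Q\phi\big\|_{-1,n}\\
\le\frac Cn\Big(\|w+LG\|_{-1,n}+|\beta|+|\gamma|+\Theta_n\sigma^{1/2}(1+\|G\|_1)\Big).
\end{multline*}
\end{proposition}

\begin{proof}
Add Lemma \ref{smooth} and Lemma \ref{cor}, the latter applied to $\psi=n\partial_i\phi$. The terms $\zeta\partial_i\phi\otimes_i(w+LG)$ are bounded by Lemma \ref{sob}(b). The terms $(1-\zeta)\partial_i\phi\otimes_iw$ are bounded by Lemma \ref{sob}(c).

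It remains to compare $\sum_i\partial_i(\zeta\partial_i\phi)$ with $\Delta\phi$. The sum $\sum_i\partial_i\zeta\,\partial_i\phi$ involves only the differences $\partial_{i+1}\phi-\partial_i\phi$, at points where $y_{i+1}-y_i\le2\sigma n$. By symmetry these differences vanish at $y_{i+1}=y_i$. So the two functions differ by $O(\sigma^{1/2}n^{-2})$ in norm. Finally, $|\<w^\dagger,G\>|\le C\sqrt{\log n}\,\|G\|_1$ by Lemma \ref{sob}.
\end{proof}

\subsection{The multiscale analysis}\label{s3.3}
We now prove Theorem \ref{fd}. All functions here are real elements of $\mc H$. Let $S=\lfloor\log_2(n/\log^4n)\rfloor$. For large $n$,
\[
|\beta|2^{S/2}\le1/S,\qquad \Theta_{2^s}\le C\sqrt S\quad\text{for }s\le S.
\]
Let $\mc V$ be the finite-dimensional space of functions supported on shapes with at least two points and diameter at most $2^S$. By \eqref{ell}, there are unique $g,g^\dagger\in\mc V$ such that
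\begin{equation}\label{gal}
\<H,w+Lg\>=\<H,w^\dagger+L^*g^\dagger\>=0\qquad\text{for all }H\in\mc V.
\end{equation}
We define
\begin{equation}\label{U}
\begin{gathered}
\D=d_0+\<w^\dagger,g\>=d_0+\<w,g^\dagger\>,\\
U=d_0+\<w^\dagger-\gamma\delta_3,g\>,\qquad U^\dagger=d_0+\<w-\gamma\delta_3,g^\dagger\>.
\end{gathered}
\end{equation}
The two expressions for $\D$ agree by \eqref{gal}. By \eqref{pos}, $\D\asymp1+\|g\|_1^2\asymp1+\|g^\dagger\|_1^2$. Since $|\<w^\dagger,g\>|\le C\sqrt S\|g\|_1$, we also have $\D\le CS$. Every statement below about $g$ has a counterpart for $g^\dagger$, obtained by applying it to $L^*$ and $-g^\dagger$.

We first measure the energy at each scale. For $y\in\bb R^3$, let $|y|_*$ be the Euclidean distance from $y$ to the diagonal. It lies between $\diam(y)/\sqrt2$ and $\sqrt{2/3}\,\diam(y)$. Fix a smooth $\mathsf b\ge0$ supported in $[\frac14,\frac12]$, with $\int_{\bb R^2}\mathsf b(|z|)\,dz=2\sqrt3$. In degree three put $\mathsf b_s(y)=4^{-s}\mathsf b(2^{-s}|y|_*)$.

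The projection of $\bb Z^3$ along the diagonal is a planar lattice of covolume $1/\sqrt3$, and the increasing triples fill one sixth of it. Hence $\<\one_3,\mathsf b_s\>=1+O(2^{-s})$. For $s\ge s_0$, a large constant, define
\[
m_s(H)=\frac{\<\mathsf b_s,H\>}{\<\mathsf b_s,\one_3\>},\qquad H^s=H-H(\{0,1\})\one_2-m_s(H)\one_3 .
\]
Let $E_s(H)$ be the part of $\|H^s\|_1^2+4^{-s}\|H^s\|^2$ carried by the shapes with diameter in $[2^{s-3},2^{s+3}]$. If $\theta$ is smooth and supported in $(\frac18,8)$, then
\begin{equation}\label{cut}
\|\theta(2^{-s}\diam)H^s\|_{1,2^s}^2\le C_\theta E_s(H).
\end{equation}
Indeed, only the moves of the two extreme points change the diameter.

\begin{lemma}\label{hardy}
We have $\sum_{s\ge s_0}E_s(H)\le C\|H\|_1^2$ and
\[
|m_{s+1}(H)-m_s(H)|^2\le CE_s(H),\qquad |m_s(H)|^2\le C\big(1+\log(r/2^s)\big)\|H\|_{1,r}^2
\]
for $r\ge2^s$. Suppose that $f$ is supported in a fixed finite set of shapes and is orthogonal to $\one_1,\one_2,\one_3$. Then $|\<f,H\>|\le C\|f\|\,\|H\|_1$, with $C$ depending on that set.
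\end{lemma}

\begin{proof}
In degrees at least four, Hardy's inequality on $\bb N^3$, applied in the last three gaps, gives $\sum|H|^2/\diam^2\le C\|H\|_1^2$. In degree two, the one-dimensional Hardy inequality gives the same bound for $H-H(\{0,1\})$. In degree three, use Poincar\'e's inequality in the region $2^{s-3}\le d_1+d_2\le2^{s+3}$ of the two gaps. This proves the first claim.

The second claim follows from $\|\mathsf b_{s+1}\|\le C2^{-s}$. For the third, sum the second up to $s'=\lfloor\log_2r\rfloor$ and use $|m_{s'}(H)|\le C\|H\|/r$. The last claim follows from Hardy's inequality in degrees at least four, and from connectedness in degrees two and three.
\end{proof}

In particular $|U|+|U^\dagger|\le C\sqrt\D$. Put
\[
E_s=E_s(g)+E_s(g^\dagger),\qquad V_s=\D-\gamma m_s(g),\qquad V_s^\dagger=\D-\gamma m_s(g^\dagger).
\]
We think of $V_s$ and $V_s^\dagger$ as the forward and backward diffusivities at scale $2^s$. By Lemma \ref{hardy},
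\begin{equation}\label{incr}
\sum_sE_s\le C\D,\qquad |V_{s+1}-V_s|\le C|\gamma|\sqrt{E_s},\qquad |V_{s_0}-U|\le C|\gamma|\sqrt\D .
\end{equation}
Also $V_s=\D$ for $s\ge S+2$.

Next we localize $g$. Fix a smooth $\theta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $s_0\le s\le S-4$ put $\theta_s=\theta(2^{-s}\diam)$ and
\[
g_s=\theta_s\,g^s,\qquad r_s=w+Lg_s .
\]
Then $g_s$ is a corrector of range $2^{s+1}$. It satisfies $\|g_s\|_1^2\le C\D$ and $d_0+\<w^\dagger,g_s\>=V_s$.

\begin{lemma}\label{loc}
For $s_0\le s\le S-4$ and $H\in\mc H$,
\begin{equation}\label{res}
|\<H,r_s\>-\gamma m_s(H)|\le C\sqrt{S\,E_s(H)\,E_s}.
\end{equation}
Moreover,
\begin{gather}
|V_s-V_s^\dagger|\le C\sqrt SE_s,\qquad V_s\ge-C\sqrt SE_s,\label{rec}\\
\sum_{s'\ge s+5}E_{s'}(g)\le C\big(|\D-V_s|+\sqrt SE_s\big).\label{top}
\end{gather}
\end{lemma}

\begin{proof}
By (K3), $\<\one_2,r_s\>=0$ and $\<\one_3,r_s\>=\gamma$. So the left side of \eqref{res} is $|\<H^s,r_s\>|$. By (K3) and \eqref{gal}, $\theta_sLg^s=-w$, and therefore $r_s=[L,\theta_s]g^s$. By Taylor's formula,
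\[
[L,\theta_s]=2^{-s}\theta'(2^{-s}\diam)\,(J^+-J^-)+O(4^{-s})
\]
in operator norm. Both terms involve only diameters within $O(R)$ of $[2^s,2^{s+1}]$. The velocity $v$ cancels in $J^+-J^-$. Hence Lemma \ref{J} at scale $2^s$, together with \eqref{cut}, proves \eqref{res}.

We now apply \eqref{res} to three functions. By \eqref{gal}, $\<g^\dagger,r_s\>=\D-V_s$, while $\gamma m_s(g^\dagger)=\D-V_s^\dagger$. This gives the first bound in \eqref{rec}.

By \eqref{pos}, $V_s\ge\<g_s,r_s\>$. Since $m_s(g_s)=0$ and $E_s(g_s)\le CE_s$, the second bound follows.

Finally let $f=g-g_s$. By \eqref{gal}, $-\<f,Lf\>=\<f,r_s\>$. We have $m_s(f)=m_s(g)$ and $E_s(f)\le CE_s$. So $\|f\|_1^2$ is bounded by the right side of \eqref{top}. Since $E_{s'}(f)=E_{s'}(g)$ for $s'\ge s+5$, Lemma \ref{hardy} gives \eqref{top}.
\end{proof}

A single localization does not have a small residual, so we average. For $B\ge4$ and $s_0+2B\le s\le S$, put
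\[
G_{s,B}=\frac1B\sum_{s-2B\le s'<s-B}g_{s'},\qquad \Sigma_{s,B}=\sum_{s-2B\le s'\le s}E_{s'} .
\]
The function $G_{s,B}$ is a corrector of range $2^{s-B}$. Apply the Cauchy--Schwarz inequality to the errors in \eqref{res}, and use Lemma \ref{hardy}. For $2^s\le r\le2^{s+B}$ we obtain
\begin{equation}\label{avg}
\|w+LG_{s,B}\|_{-1,r}^2\le C\big(\gamma^2B+SB^{-2}\Sigma_{s,B}\big).
\end{equation}
If $\gamma=0$, this holds in the norm dual to $\|\cdot\|_1$.

The next lemma passes from one scale to the following one. Let $\kappa=\sqrt3\log2/\pi$ and $B=\lceil S^{1/4}\rceil$, and write $\Sigma_s=\Sigma_{s,B}$.

\begin{lemma}[Iterative identity]\label{iter}
For $3B\le s\le S-4$,
\begin{multline*}
\big|V_{s+1}V_{s+1}^\dagger-V_sV_s^\dagger-2\kappa\gamma^2\big|\\
\le C|\gamma|\sqrt{E_s}\,\Big(|\gamma|\sqrt B+|\gamma|\sqrt{B\Sigma_s}+\frac{\sqrt{S\Sigma_s}}{B}+\frac1S\Big).
\end{multline*}
\end{lemma}

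\begin{proof}
Let $\phi$ be the function of $|y|_*$ which solves $-\Delta\phi=\mathsf b_s-\mathsf b_{s+1}$ and vanishes for $|y|_*\ge2^s$. This is a radial problem in the plane. Using the logarithmic potential we find
\[
\phi=\frac{2\sqrt3}{2\pi}\log2=\kappa\qquad\text{for }|y|_*\le2^{s-2}.
\]
The function $2^{-s}\phi$ is a symmetric kernel at scale $2^s$, with $p=3$ and $k=0$.

Apply Proposition \ref{two} to the gas $L^*$ and the corrector $-G_{s,B}^\dagger$. Here $\sigma=2^{-B/3}$. Let $\bar V^\dagger$ be the average of $V_{s'}^\dagger$ over $s-2B\le s'<s-B$. Using \eqref{avg}, $|\beta|2^{s/2}\le1/S$ and $\D\le CS$, we obtain $\tilde\phi\in\mc V$ such that
\[
\|L^*\tilde\phi-\bar V^\dagger\Delta\phi\|_{-1,2^s}\le C\varrho,\qquad \varrho=|\gamma|\sqrt B+B^{-1}\sqrt{S\Sigma_s}+S^{-1}.
\]
On shapes of diameter at most $2^{s-2}+2R$ we have $\tilde\phi=\kappa\one_3$. Therefore $\<w,\tilde\phi\>=\kappa\gamma$. By (K3), $L^*\tilde\phi$ is supported on diameters in $[2^{s-2},2^{s+2}]$, and the same is true of $\Delta\phi$. By \eqref{gal}, (K3) and \eqref{cut},
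\[
\kappa\gamma=-\<g^s,L^*\tilde\phi\>=\bar V^\dagger\<g^s,\mathsf b_s-\mathsf b_{s+1}\>+O\big(\varrho\sqrt{E_s}\big).
\]
The last inner product equals $(m_s(g)-m_{s+1}(g))(1+O(2^{-s}))$. Since $|\bar V^\dagger|\le CS$ and $s\ge3B$, the correction is absorbed in the error. Multiplying by $\gamma$, we get
\[
\kappa\gamma^2=\bar V^\dagger\,(V_{s+1}-V_s)+O\big(|\gamma|\varrho\sqrt{E_s}\big).
\]
By \eqref{incr}, $|\bar V^\dagger-V_s^\dagger|\le C|\gamma|\sqrt{B\Sigma_s}$, so we may replace $\bar V^\dagger$ by $V_s^\dagger$. Add the identity with the roles of $g$ and $g^\dagger$ exchanged. The product of the two increments is $O(\gamma^2E_s)$, which is within the stated error.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fd}]
Put $a=|\gamma|\sqrt S$, and recall that $\gamma$ is bounded. We have $\sum_sE_s\le C\D$ and $\sum_s\Sigma_s\le CB\D$. So the errors in Lemma \ref{iter} add up to at most
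\[
C\big(\gamma^2\sqrt{BS\D}+\gamma^2B\D+|\gamma|\sqrt{S/B}\,\D\big)\le CS^{-1/8}(a+\D)^2 .
\]
By \eqref{incr}, $V_{S-3}=\D+O(|\gamma|\sqrt\D)$ and $V_{3B}=U+O(|\gamma|\sqrt{B\D})$, and likewise for $V^\dagger$. Summing Lemma \ref{iter}, we obtain
\[
\D^2=UU^\dagger+2\kappa a^2+O\big(S^{-1/8}(a+\D)^2\big).
\]
Since $|UU^\dagger|\le C\D$ and $\D\ge C^{-1}$, it follows that $\D\asymp1+a$. This also proves \eqref{law}.

It remains to show that the top scales carry little energy. Choose $s\in[S-2S^{7/8},S-S^{7/8}]$ with $E_s\le CS^{-7/8}\D$. Summing Lemma \ref{iter} from $s$ upwards gives
\[
V_sV_s^\dagger=\D^2\big(1+O(S^{-1/8})\big).
\]
By \eqref{rec}, $|V_s-V_s^\dagger|\le CS^{-3/8}\D$ and $V_s\ge-CS^{-3/8}\D$. Hence both $V_s$ and $V_s^\dagger$ equal $\D(1+O(S^{-1/8}))$. By \eqref{top},
\begin{equation}\label{small}
\sum_{s'\ge s+5}E_{s'}\le CS^{-1/8}\D .
\end{equation}

Let $B'=\lceil S^{11/24}\rceil$ and $G=G_{S,B'}$, and define $G^\dagger$ in the same way. Their range is at most $\ell$. By \eqref{avg} and \eqref{small},
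\[
\|w+LG\|_{-1,n}^2\le C\big(\gamma^2S^{11/24}+S^{-1/24}\D\big)\le CS^{-1/24}\D .
\]
The number $d_0+\<w^\dagger,G\>$ is an average of values $V_{s'}$ with $s'\ge S-2B'$. By \eqref{incr} and \eqref{small}, it differs from $\D$ by at most
\[
C|\gamma|\,(B'S^{-1/8}\D)^{1/2}\le CS^{-1/12}\D .\qedhere
\]
\end{proof}

\section{Proof of the equilibrium fluctuations}\label{s4}

We return to the sequence of Theorem \ref{t2}. Since $D_n\le C\sqrt{\log n}$, Theorem \ref{fd} applies to the $n$-th gas at scale $n$. We usually omit the index $n$ from $L,v,\beta,\gamma,\D,G$. With $\ell$ as in that theorem, $\sigma$ decays faster than any power of $\log n$. Also $\gamma^2\le C\D/\sqrt{\log n}$. So the right side in Proposition \ref{two} is $o(\sqrt\D/n)$.

\subsection{The effective diffusivity}
For a fixed gas with $\beta=\gamma=0$, the next lemma shows that $\D$ has a positive limit. For now we take this limit as the definition of $D_*$. In Section \ref{s5.1} we check that it equals $\lim D(t)$.

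\begin{lemma}\label{eff}
For a fixed gas with $\beta=\gamma=0$, $\D$ converges to a positive limit as $n\to\infty$. Along the sequence of Theorem \ref{t2}, $\D/D_n\to1$.
\end{lemma}

\begin{proof}
Along a subsequence on which $\D\to\infty$, the second claim follows from \eqref{law}. Consider a subsequence on which $\D$ is bounded. Then $\gamma_n\to0$, so the limiting gas has $\beta=\gamma=0$. We mark the objects of the limiting gas by $\infty$.

Given $\epsilon>0$, Theorem \ref{fd} provides a finitely supported $F$ such that
\[
|\<H,w_\infty^\dagger+L_\infty^*F\>|\le\epsilon\|H\|_1\qquad\text{for all }H.
\]
The functions $f_n=w^\dagger-\gamma\delta_3+L^*F$ of the $n$-th gas have a common finite support. They are orthogonal to $\one_1,\one_2,\one_3$, and they converge to $w_\infty^\dagger+L_\infty^*F$. By Lemma \ref{hardy} and \eqref{gal},
\[
U=d_0+\<F,w\>+\<f_n,g\>=d_{0,\infty}+\<F,w_\infty\>+O(\epsilon)+o(1).
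\]
Thus $U$ converges to a limit which depends only on the limiting gas, and so does $U^\dagger$. For the constant sequence, $\D$ is bounded above and below, and $U=U^\dagger=\D$. This proves the first claim and shows that both limits equal $D_*$. The second claim follows from \eqref{law}.
\end{proof}

\subsection{Limit points of the resolvents}
Let $\mathfrak F=\bigoplus_{p\ge0}L^2(\{y_1<\dots<y_p\})$. By the Wiener--It\^o expansion, this is the $L^2$ space of white noise. We extend its elements symmetrically, and we let $\mathfrak H^1$ be the subspace on which $\|u\|^2+\|\nabla u\|^2<\infty$. For real $u$ and $\phi$, put
\[
\mc B(u,\phi)=\sum_{p}\sum_{i=1}^p\int_{y_1<\dots<y_p}\partial_i\phi_p(y)\,u_{p+1}(y_1,\dots,y_i,y_i,\dots,y_p)\,dy .
\]
The generator of \eqref{sbe} acts on $\phi$ of finite degree by
\begin{equation}\label{gen}
\<u,\mc L\phi\>=-\<\nabla u,\nabla\phi\>+b\,\{\mc B(u,\phi)-\mc B(\phi,u)\}.
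\end{equation}
For smooth symmetric $\phi$, integration by parts gives $-\mc B(\phi,u)=\<u,\mc Q_-\phi\>$, because the boundary terms cancel in pairs. Let $\mc P_t$ be the semigroup of $Y$ on $\mathfrak F$, and let $\mc R=\int_0^\infty e^{-t}\mc P_t\,dt$. The following is proved in Appendix \ref{A}.

\begin{proposition}\label{uniq}
For $f\in\mathfrak F$, the function $u=\mc R^*f$ is the only element of $\mathfrak H^1$ such that $\<u,(1-\mc L)\phi\>=\<f,\phi\>$ for all $\phi\in\mathfrak H^1$ of finite degree.
\end{proposition}

Embed $L^2(\nu_{\rho_n})$ isometrically in $\mathfrak F$ by
\[
(\pi_nf)_p(y)=n^{p/2}f(\{\lceil ny_1\rceil,\dots,\lceil ny_p\rceil\}),
\]
with the value $0$ if two of these integers coincide. Weak and strong convergence of $f_n\in L^2(\nu_{\rho_n})$ refer to $\pi_nf_n$. Let $\K$ act as $\ii k$ on $\mc H_k$ and as $0$ on constants. Then $e^{\K}$ is the unit translation, and
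\[
\mc L_n=t_n(L-v\K)
\]
generates the rescaled dynamics in the moving frame.

A \emph{test kernel} of degree $p$ is a function $\psi=\int\psi_\lambda\,d\lambda$ on $\bb R^p$ of the following form. The function $\psi_\lambda(y)$ is smooth in $(\lambda,y)$, it is multiplied by $e^{\ii\lambda t}$ under the diagonal translation by $t$, and it vanishes when $|\lambda|$ or $\max y-\min y$ is large. Symmetric test kernels are dense in each degree of $\mathfrak H^1$.

Put $\iota_n\psi(A)=n^{-p/2}\psi(A/n)$. Its component in $\mc H_k$ is $2\pi\sqrt n$ times a kernel at scale $n$, and it vanishes unless $|k|\le M/n$. By Plancherel's identity, the estimates of Section \ref{s3.2} hold for $\iota_n\psi$ in $L^2(\nu_{\rho_n})$, with $\ii k$ replaced by $\K$.

Let $\nabla_iu(A)$ be the increment of $u$ when the $i$-th point of $A$ moves one step to the right. It is set to zero if that site is occupied. The Dirichlet form alone bounds $n\nabla_iu$ only by a multiple of $\sqrt\D$. The next lemma removes this factor for smooth averages.

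\begin{lemma}\label{grad}
Let $\psi=(\psi_{p,i})_{i\le p}$ be a finite family of test kernels, where $\psi_{p,i}$ has degree $p$. Let $\|\psi\|^2$ be the sum of their squared $L^2$ norms on $\{y_1<\dots<y_p\}$. For $u$ in the domain of $\mc L_n^*$,
\[
n\Big|\sum_{p,i}\<\nabla_iu,\iota_n\psi_{p,i}\>\Big|\le\big(C\|\psi\|+o(1)\big)\big(\|u\|+t_n^{1/2}\|u\|_1+\|\mc L_n^*u\|\big).
\]
The constant $C$ depends neither on $\psi$ nor on the degrees, and $o(1)$ is uniform in $u$.
\end{lemma}

\begin{proof}
Normalize the last factor to be $1$, so that $\|u\|_{1,n}\le C\sqrt\D/n$. If $\D$ stays bounded, the claim is the Cauchy--Schwarz inequality. By passing to subsequences, we may thus assume $\D\to\infty$. Put
\[
X=\sum_{p,i}\zeta\iota_n\psi_{p,i}\otimes_iG,\qquad \Xi=\sum_{p,i}\partial_i(\zeta\iota_n\psi_{p,i}),
\]
and define $X^\dagger$ in the same way from $G^\dagger$.

By Lemma \ref{hardy}, $\|w-w^\dagger\|_{-1,n}\le C$. Theorem \ref{fd} then gives $\|LG-L^*G^\dagger\|_{-1,n}=o(\sqrt\D)$. Apply Lemma \ref{cor} to $L$ and to $L^*$. Up to an error of dual norm $o(\sqrt\D)$,
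\begin{equation}\label{fb}
(L-v\K)X-(L^*+v\K)X^\dagger=\big(\<w^\dagger,G\>+\<w,G^\dagger\>\big)\,\Xi .
\end{equation}
The coefficient on the right is $2\D(1+o(1))$.

We pair \eqref{fb} with $u$. First,
\[
|\<u,(L-v\K)X\>|\le t_n^{-1}\|X\|=o(\D/n),
\]
and the same holds for $X^\dagger$. Writing $L^*+v\K=(L+L^*)-(L-v\K)$ and using \eqref{ell}, we get
\[
|\<u,(L^*+v\K)X^\dagger\>|\le C\|u\|_1\|X^\dagger\|_1+o(\D/n).
\]
Since $\sigma n\gg\ell$, the terms of $X^\dagger$ have disjoint supports, and no single move connects two of them. A move changes the shape of the cluster by at most one step, and the arguments of $\zeta\iota_n\psi_{p,i}$ by at most one. Hence $\|X^\dagger\|_1\le(C\|\psi\|+o(1))\sqrt\D$, with $C$ independent of the degrees. We conclude that $n|\<u,\Xi\>|\le C\|\psi\|+o(1)$.

Finally, inserting $\zeta$ in the sum of the lemma costs $O(n\|u\|_1\sigma^{1/2})=o(1)$. A summation by parts then turns that sum into $-\<u,\Xi\>+O((\sigma n)^{-2})$.
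\end{proof}

\begin{proposition}\label{weak}
If $f_n\to f$ weakly, then $u_n=(1-\mc L_n^*)^{-1}f_n$ converges weakly to $\mc R^*f$.
\end{proposition}

\begin{proof}
We may take all functions real. By \eqref{ell}, the quantities $\|u_n\|$, $t_n^{1/2}\|u_n\|_1$ and $\|\mc L_n^*u_n\|$ are bounded. Let $u$ be a weak limit of $u_n$ along a subsequence.

If $\psi$ vanishes near the walls $y_i=y_{i+1}$, summation by parts shows that $n\<\nabla_iu_n,\iota_n\psi\>\to-\<u,\partial_i\psi\>$. By Lemma \ref{grad}, it follows that $u\in\mathfrak H^1$. Any test kernel can be approximated in $L^2$ by such $\psi$. Using Lemma \ref{grad} again, we get
\begin{equation}\label{gconv}
n\<\nabla_iu_n,\iota_n\psi\>\to\<\partial_iu,\psi\>\qquad\text{for every test kernel }\psi .
\end{equation}

This implies convergence of traces. Let $\psi$ have degree $p$. Extend it to a test kernel $\psi^+$ of degree $p+1$ as follows. Blow up the $i$-th point into two points at distance $d$, and multiply by a smooth compactly supported function of $d$ which equals $1$ near $0$. Increasing $d$ moves the points of index $j>i$, starting with the rightmost. Summation by parts in $d$ therefore gives
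\[
\sqrt n\,\<u_n,\iota_n\psi\otimes_i\delta_2\>=-n\sum_{j>i}\<\nabla_ju_n,\iota_n\psi^+\>-\<u_n,\iota_n\partial_d\psi^+\>+o(1).
\]
By \eqref{gconv}, the right side converges to $-\int\partial_d(u\psi^+)$. This is the integral of $\psi$ against the trace of $u$ on $\{d=0\}$.

Now let $\phi$ be a symmetric test kernel, and let $\tilde\phi_n$ be the correction of $\iota_n\phi$ given by Proposition \ref{two}. It has bounded degree, so it belongs to the domain of $\mc L_n$. It converges strongly to $\phi$, and
\[
\<f_n,\tilde\phi_n\>=\<u_n,\tilde\phi_n\>-\<u_n,\mc L_n\tilde\phi_n\>.
\]
In the last term, the error of Proposition \ref{two} contributes at most $t_n\|u_n\|_{1,n}\,o(\sqrt\D/n)=o(1)$. By Lemma \ref{eff}, the Laplacian term converges to $\<u,\Delta\phi\>$. Since $t_n\beta n^{-3/2}\to b$, the term with $\mc Q_-$ converges to $b\<u,\mc Q_-\phi\>$. By the convergence of traces, the term with $\mc Q_+$ converges to $b\,\mc B(u,\phi)$.

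Hence $\<u,(1-\mc L)\phi\>=\<f,\phi\>$. By density and \eqref{Bbound}, this extends to all $\phi\in\mathfrak H^1$ of finite degree. Proposition \ref{uniq} gives $u=\mc R^*f$.
\end{proof}

\subsection{Convergence of the density field}
Let $F_n\to F$ strongly and $f_n\to f$ weakly. By Proposition \ref{weak},
\[
\<f_n,(1-\mc L_n)^{-1}F_n\>\to\<f,\mc RF\>.
\]
Since this holds for every weakly convergent sequence $f_n$, the functions $(1-\mc L_n)^{-1}F_n$ converge strongly to $\mc RF$. By the Trotter--Kato theorem for varying spaces \cite[Chapter 1, Theorem 6.5]{EK}, $e^{t\mc L_n}F_n\to\mc P_tF$ strongly for every $t$.

For such a sequence we have $\sup_{|a|\le1}\|e^{a\K}F_n-F_n\|\to0$, as one checks first for $F_n=\iota_n\phi$. We may therefore replace the shift $vtt_n$ by its integer part.

The function $\exp\{\ii Y_0^n(\varphi)\}$ is a product over the sites, so its coefficients are explicit. In each degree they converge to those of $\exp\{\ii Y_0(\varphi)\}$. Both functions have norm one, so the convergence is strong. These exponentials are total in $\mathfrak F$ and closed under products. Hence multiplication by $\exp\{\ii Y_0^n(\varphi)\}$ preserves strong convergence.

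By the Markov property, $E\big[\prod_j\exp\{\ii Y^n_{s_j}(\varphi_j)\}\big]$ is obtained by applying such multiplications and the semigroup alternately to the constant $1$, and then taking the mean. It therefore converges to the same expression for $Y$. This proves Theorem \ref{t2}.

\section{Diffusivity and height fluctuations}\label{s5}

\subsection{The diffusivity}\label{s5.1}
We prove Theorem \ref{t1}. The Fourier transform of the two-point function is
\[
\hat S(k,t)=\chi^{-1}\sum_xe^{\ii kx}\,\mathrm{Cov}\big(\eta_t(x),\eta_0(0)\big)=\<\delta_1,e^{tL(k)}\delta_1\>.
\]
Expand it to second order in $k$, using \eqref{Lk}, $L\delta_1=L^*\delta_1=0$, and \eqref{w} with $\beta=0$. This gives the Green--Kubo formula
\[
D(t)=d_0+t^{-1}I(w^\dagger,w),\qquad I(f',f)=\int_0^t\!\!\int_0^{s}\<f',e^{uL}f\>\,du\,ds .
\]
Let $n=\sqrt t$. By \eqref{ell} and Gronwall's inequality,
\[
\int_0^t\|e^{uL}f\|_{1,n}^2\,du\le C\|f\|^2,\qquad |I(f',f)|\le Ct\,\|f'\|_{-1,n}\|f\|_{-1,n},
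\]
and the same holds for $L^*$. Put $r=w+LG$ and $r^\dagger=w^\dagger+L^*G^\dagger$. Then
\[
I(w^\dagger,w)=I(w^\dagger,-LG)+I(-L^*G^\dagger,r)+I(r^\dagger,r).
\]
The first term equals $t\<w^\dagger,G\>-\int_0^t\<w^\dagger,e^{uL}G\>\,du$. The integral is at most $C\sqrt{t\log n}\,\|G\|$, which is $O(t\varepsilon\D)$. In the same way, the second term is $t\<G^\dagger,r\>+O(t\varepsilon\D)=O(t\sqrt\varepsilon\,\D)$. The third term is $O(t\varepsilon\D)$.

Hence $D(t)=\D(1+O(\sqrt\varepsilon))$. If $\gamma=0$, we conclude by Lemma \ref{eff}. If $\gamma\neq0$, we conclude by \eqref{law}, with $\log n=\frac12\log t$.

\subsection{Convergence of height fluctuations}
To pass from the density to the height we must control the very long wavelengths.

\begin{lemma}\label{low}
Under the hypotheses of Theorem \ref{t2}, for fixed $t$ and $|k|\le1/n$,
\[
1-\re\big[e^{-\ii kvtt_n}\hat S(k,tt_n)\big]\le C_t\,(nk)^2 .
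\]
\end{lemma}

\begin{proof}
We work in $\mc H_k$, identified with $\mc H$. Let $u=(1-\mc L_n^*)^{-1}\delta_1$ and $q=\re\<\delta_1,\delta_1-u\>$. Let $u'$ be the part of $u$ of degree at least two. Since $\delta_1-u=-\mc L_n^*u$, \eqref{ell} gives
\[
\|u'\|^2+\|\mc L_n^*u\|^2+t_n\|u\|_1^2\le Cq .
\]

Repeat the proof of Lemma \ref{grad} in the single space $\mc H_k$, with $p=2$. All the functions paired with $u$ vanish on singletons, so $\|u\|$ may be replaced by $\|u'\|$. Summing by parts in the gap against a smooth cutoff at scale $n$, we obtain $|u(\{0,1\})|\le C\sqrt{q/n}$.

By \eqref{Lk}, \eqref{rest} and Theorem \ref{fd},
\[
(L(k)-\ii kv)(\delta_1+\ii kG)=\ii k\beta\delta_2+O(k^2\D)\,\delta_1+f ,
\]
where $f$ vanishes on singletons and $\|f\|_{-1,n}\le C|k|\sqrt\D$. Pair this identity with $t_nu$. The left side becomes $-\<\delta_1-u,\delta_1+\ii kG\>$. Using $t_n|\beta|\le Cn^{3/2}$ and $\|G\|\le Cn$, we get
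\[
q\le C(nk)^2+C|nk|\sqrt q .
\]
Hence $q\le C(nk)^2$.

Finally, let $\alpha(s)^2=2-2\re\<\delta_1,e^{s\mc L_n}\delta_1\>$. In a unitary dilation of the semigroup, $\alpha(s)$ is the distance travelled by $\delta_1$ in time $s$. So $\alpha(t)\le\alpha(s)+\alpha(|t-s|)$. Average over $s\in[0,t+1]$ and use $\int_0^\infty e^{-s}\alpha(s)^2ds=2q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We use the averaging device of Rost and Vares \cite{RV}, as in \cite{GJ}. Let $T=tt_n$. The sequence
\[
x\mapsto\mathsf h_T(x+\lfloor vT\rfloor)-\mathsf h_0(x)
\]
is stationary, ergodic and square integrable. Its increments are $\eta_T(x+\lfloor vT\rfloor)-\eta_0(x)$. Hence its spectral density is
\[
2\chi\,\big(1-\re[e^{-\ii k\lfloor vT\rfloor}\hat S(k,T)]\big)\,|e^{\ii k}-1|^{-2}.
\]
This is at most $Cn^2$. For $|k|\ge1/n$ the bound is trivial. For $|k|\le1/n$ it follows from Lemma \ref{low}, since rounding the shift costs only $O(k^2)$ and a constant factor in the numerator.

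Let $\bar h^n_t$ be the average of $h^n_t$ over $[0,l]$. It follows that $\limsup_n\mathrm{Var}(\bar h^n_t-\bar h^n_0)\le C/l$. Now write
\[
h^n_t(x)=\big(h^n_t(x)-\bar h^n_t\big)+\big(\bar h^n_t-\bar h^n_0\big)+\bar h^n_0 .
\]
Up to errors that vanish in $L^2$, the first and third terms are $Y^n_t$ and $Y^n_0$ applied to fixed $L^2$ functions. By Theorem \ref{t2} and approximation in $L^2$, they converge jointly, for any finite set of points $(t,x)$.

The same decomposition holds for $h-E[h]$. Its middle term vanishes as $l\to\infty$, by the ergodic theorem for $x\mapsto h_t(x)-h_0(x)$. Letting $n\to\infty$ and then $l\to\infty$ proves the theorem.
\end{proof}

\appendix
\section{The resolvent of the limiting equation}\label{A}

We prove Proposition \ref{uniq}. The process $Y$ is Markov, with a strongly continuous semigroup on $\mathfrak F$, and it is the stationary energy solution of \eqref{sbe}. We use two known facts about it; see \cite{GuJ,GP1} and \cite[Sections 4 and 5]{GP2}. Let $\mathfrak H^{-1}$ be the dual of $\mathfrak H^1$.
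\begin{itemize}
\item[(a)] For polynomial cylinder functions $F$,
\[
E\Big[\Big(\int_0^tF(Y_s)\,ds\Big)^2\Big]\le C(t+t^2)\|F\|_{\mathfrak H^{-1}}^2 .
\]
This defines the time integral for every $F\in\mathfrak H^{-1}$.
\item[(b)] For polynomial cylinder functions $\phi$, the process $\phi(Y_t)-\int_0^t\mc L\phi(Y_s)\,ds$ is a martingale, where $\mc L\phi\in\mathfrak H^{-1}$ is given by \eqref{gen}.
\end{itemize}

We first bound $\mc B$. If $u$ is symmetric in $p+1$ variables, then
\[
\int_{\bb R^p}|u(y_1,y)|^2\,dy\le2\|u\|_{L^2(\bb R^{p+1})}\|\partial_1u\|_{L^2(\bb R^{p+1})} .
\]
Also $\mc B(u_{p+1},\phi_p)=\frac{p}{p!}\int_{\bb R^p}\partial_1\phi_p(y)\,u_{p+1}(y_1,y)\,dy$. The Cauchy--Schwarz inequality and symmetry give
\begin{equation}\label{Bbound}
|\mc B(u_{p+1},\phi_p)|\le C(p+1)^{3/4}\|u_{p+1}\|_{\mathfrak H^1}\|\phi_p\|_{\mathfrak H^1}.
\end{equation}

Let $u=\mc R^*f$, so that $\<u,F\>=E\big[f(Y_0)\int_0^\infty e^{-t}F(Y_t)\,dt\big]$. By (a) and an integration by parts in $t$, this is at most $C\|f\|\,\|F\|_{\mathfrak H^{-1}}$. Hence $u\in\mathfrak H^1$. By (b), $u$ satisfies the equation for polynomial cylinder functions. By \eqref{Bbound}, it does so for all $\phi\in\mathfrak H^1$ of finite degree.

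For uniqueness, let $u\in\mathfrak H^1$ be a real solution with $f=0$. Test the equation with the projection $u_{\le p}$ of $u$ on the degrees at most $p$. All the terms in $\mc B$ cancel except one, so
\[
\|u_{\le p}\|_{\mathfrak H^1}^2=b\,\mc B(u_{p+1},u_p)\le C|b|(p+1)^{3/4}\|u_p\|_{\mathfrak H^1}\|u_{p+1}\|_{\mathfrak H^1}.
\]
Since $\sum_p\|u_p\|_{\mathfrak H^1}^2<\infty$, the right side tends to zero along a subsequence. Therefore $u=0$.

\end{document}
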